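\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Limit shapes of the Gauss curvature flow below the affine exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gauss curvature flow, affine exponent, limit shape, isotropic $L_p$ Minkowski problem}

\begin{abstract}
We determine the final shape of every convex body in $\mathbb R^n$ under the $\alpha$-Gauss curvature flow, for all $\alpha$ in an interval just below the affine exponent $\frac1{n+1}$. No symmetry is assumed. After affine normalization, each solution converges to one of exactly $n$ universal bodies $P_1,\dots,P_n$. The body $P_n$ is the ball. A solution converging to $P_k$ with $k<n$ becomes thin in exactly $k$ directions, according to a universal power law. An open and dense set of bodies converges to $P_1$, so the generic body disappears as a flat lens.
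\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Firey \cite{Fir74} asked what shape a convex stone takes as it wears away. In the power-law form of his model, a convex body $K\subset\mathbb R^n$ moves inwards with speed $\mathcal K^\alpha$, where $\mathcal K$ is the Gauss curvature. The support function $h$ of the evolving body $K_t$ satisfies
\begin{equation}\label{eq:flow}
 \partial_th=-\det(\nabla^2h+hI)^{-\alpha}\quad\text{on }\Sph,
\end{equation}
and $K_t$ shrinks to a point at a finite time $t_K$. For $\alpha\ge\frac1{n+1}$ the final shape is known. At the affine exponent $\alpha=\frac1{n+1}$ it is an ellipsoid, by Andrews \cite{And96}. For larger $\alpha$ it is a ball, by work of many authors culminating in Andrews--Guan--Ni \cite{AGN16} and Brendle--Choi--Daskalopoulos \cite{BCD17}.

Below the affine exponent, most of what is known concerns homothetic solutions. With $p=1-1/\alpha<-n$, these correspond to solutions of the isotropic $L_p$ Minkowski problem
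\begin{equation}\label{eq:iso}
 h^{1-p}\det(\nabla^2h+hI)=1.
\end{equation}
Andrews \cite{And03} classified them in the plane. For $n\ge3$, Wan \cite{Wan} proved that the ball is the only one for $p$ in an explicit interval below $-n$. Uniqueness near $-n$ was found independently by Liu--Lu \cite{LiuLu} and Rajpal \cite{Rajpal}. Non-round solutions exist for $p<-2n-3$ \cite{And00,AR}, and in high dimensions also slightly above this value \cite{LiuLu,GW}.

These results do not describe the flow, because the ball is unstable when $\alpha<\frac1{n+1}$. For curves, Andrews \cite{And02} showed that the isoperimetric ratio generically becomes unbounded. Andrews and Rajpal \cite{AR} add an affine correction to the flow which prevents this degeneration, and obtain subsequential convergence to homothetic solutions. For the uncorrected flow, Firey's question remains:
\begin{quote}
\emph{What is the final shape of an arbitrary convex body when $\alpha<\frac1{n+1}$?}
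\end{quote}
We answer it in every dimension for $\alpha$ near $\frac1{n+1}$. Throughout,
\[
 \alpha=\frac1{n+1+\eps},\qquad p=-n-\eps .
\]
Let $r_1(t)\le\dots\le r_n(t)$ be the semi-axes of the John ellipsoid of $K_t$. We write $f\asymp g$ if $f/g$ and $g/f$ stay bounded as $t\to t_K$. Convergence of bodies is in the Hausdorff metric.

\begin{thm}\label{thm-main}
For each $n\ge2$ there is $\eps_*>0$ with the following property. If $0<\eps<\eps_*$, there are convex bodies $P_1,\dots,P_n$ and positive numbers $\gamma_1,\dots,\gamma_{n-1}$, depending only on $n$ and $\eps$, such that every convex body $K$ has a type $k\in\{1,\dots,n\}$ for which the following hold.
\begin{enumerate}[(1)]
\item There are affine maps $\Phi_t$ with $\Phi_t(K_t)\to P_k$ as $t\to t_K$.
\item If $k=n$, the maps $\Phi_t$ can be chosen to be homotheties. If $k<n$, then
\[
 r_1\asymp\dots\asymp r_k\asymp r_n^{1+\gamma_k},\qquad r_{k+1}\asymp\dots\asymp r_n .
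\]
\end{enumerate}
The body $P_k$ is invariant under $O(k)\times O(n-k)$, the body $P_n$ is the unit ball, and no two of the $P_k$ are affinely equivalent.
\end{thm}

The limit shapes can be computed to first order. Let $x_E$ be the projection of $x$ to $E=\mathbb R^k\times\{0\}$, and let $\pi$ be the orthogonal projection onto the spherical harmonics of degree at most two. We show that, as $\eps\to0$,
\begin{equation}\label{eq:expansion}
 h_{P_k}=1+\eps(\Delta+2n)^{-1}(1-\pi)\log|x_E|+o(\eps),\qquad
 \gamma_k=\frac{n+2}{2k(n+1)}\,\eps+o(\eps).
\end{equation}

Our second result identifies the shape of a typical stone.

\begin{thm}\label{thm-generic}
Let $0<\eps<\eps_*$. Each type $1,\dots,n$ occurs. For each $l$, the convex bodies of type at most $l$ form an open set. The bodies of type $1$ form an open and dense set.
\end{thm}

Thus a generic body becomes thin in one direction, and its affine shape tends to a fixed body of revolution which is not an ellipsoid. A homothetic solution has type $n$, so the static uniqueness theorem is a special case.

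\begin{cor}\label{cor}
Let $0<\eps<\eps_*$. A solution of \eqref{eq:flow} either shrinks to a round point or has isoperimetric ratio tending to infinity, and the second alternative is generic. In particular, the unit ball is the only solution of \eqref{eq:iso}.
\end{cor}

\begin{rem}
The number $\eps_*$ comes from compactness and, unlike the constant in \cite{Wan}, is not explicit. Some restriction on $\eps$ is necessary, since Theorem \ref{thm-main} fails as soon as \eqref{eq:iso} has a non-round solution. We do not determine the optimal range, nor the optimal regularity of $P_k$.
\end{rem}

The proof follows the flow in a frame in which $K_t$ is almost round. The use of linear maps to control the degree-two instability also underlies \cite{AR}. In our frame the speed acquires a weight $\langle Qx,x\rangle^{\eps\alpha/2}$, and the matrix $Q$ degenerates along most solutions. The weight then tends to zero on a great subsphere, so the equation is not a smooth perturbation of the affine normal flow. Our main estimate, Proposition \ref{prop:key}, shows that differences of solutions nevertheless obey the linearized affine flow, uniformly in $Q$. Away from the subsphere we use the small perturbation theory of Savin \cite{Sav07} and Wang \cite{Wang13}. Near it we use the Harnack inequality, continuity of mixed volumes, and barriers obtained from the Minkowski problem in the spirit of the Aleksandrov maximum principle. The remaining arguments are invariant cone estimates of the kind familiar from stable manifold theory.

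Section \ref{sec:2} sets up the weighted flow and its linearization. Section \ref{sec:3} proves the main estimate, and Section \ref{sec:4} defines the type. Theorems \ref{thm-main} and \ref{thm-generic} are proved in Sections \ref{sec:5} and \ref{sec:6}.

\section{Preliminaries}\label{sec:2}

\subsection{Convex bodies and the flow}\

Put $m=n-1$ and $D^2h=\nabla^2h+hI$. Support functions are extended $1$-homogeneously. We use the rotation invariant probability measure $\mu$ on $\Sph$, with $L^r$ norms $\|\cdot\|_r$ and supremum norm $\|\cdot\|$. The letters $C,c$ denote positive constants depending only on $n$. We need the following known results.

\begin{enumerate}[({A}1)]
\item For $0<\alpha\le1/m$, every convex body is the initial value of a unique solution of \eqref{eq:flow}. It is smooth and uniformly convex for $t>0$ and shrinks to a point \cite{And96,And00}. By comparison with dilates, it depends continuously on the initial body.
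\item For $\alpha=\frac1{n+1}$, the rescaled bodies converge to an ellipsoid \cite{And96}.
\item If a solution is smooth and uniformly convex for $t>t_0$, its speed $F=-\partial_th$ is such that $(t-t_0)^{m\alpha/(1+m\alpha)}F(x,t)$ is non-decreasing in $t$ \cite{Chow91,And94}. Hence so is $(t-t_0)F(x,t)$.
\item Every smooth positive even function on $\Sph$ equals $\det D^2\psi$ for a smooth even support function $\psi$ \cite{CY76}.
\item Let $\varphi$ be a smooth solution of a degenerate parabolic equation which is smooth and uniformly parabolic near the jets of $\varphi$. A solution that is sufficiently $C^0$-close to $\varphi$ on a parabolic cylinder is close to $\varphi$ in the parabolic $C^{2,1/2}$ norm on a smaller cylinder. The constants depend only on the structure of the equation near those jets \cite{Wang13}.
\end{enumerate}

\subsection{The weighted flow}\

Let $\mathcal Q$ be the set of positive semidefinite matrices of trace one, and let $\mathcal Q_+$ consist of the invertible ones. Write $Q(x)=\langle Qx,x\rangle$. If $v$ is a unit eigenvector for the largest eigenvalue, then
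\begin{equation}\label{eq:Qbound}
 \tfrac1n\langle v,x\rangle^2\le Q(x)\le1\quad\text{on }\Sph .
\end{equation}
Hence $Q\mapsto\log Q(\cdot)$ is bounded and continuous from $\mathcal Q$ to $L^n$. For $Q\in\mathcal Q_+$ we consider
\begin{equation}\label{eq:weighted}
 \det D^2h=Q(x)^{\eps/2}F^{p-1},\qquad F=-\partial_th>0 .
\end{equation}
For $Q=I/n$ this is \eqref{eq:flow}, up to a constant time factor.

Extend the curvature function $f_K=\det D^2h_K$ with degree $-n-1$. Then $f_{AK}(x)=(\det A)^2f_K(A^tx)$; see \cite{Sch14}. Therefore, if $h$ solves \eqref{eq:weighted}, then $h(A^tx,t_0+\omega t)+\langle z,x\rangle$ solves it with weight matrix
\begin{equation}\label{eq:transform}
 \frac{AQA^t}{\tr(AQA^t)},\qquad\text{provided that}\quad \omega^{1-p}(\det A)^2\tr(AQA^t)^{\eps/2}=1 .
\end{equation}
So the solutions of \eqref{eq:weighted} are the linear images of solutions of \eqref{eq:flow}, and (A1) and (A3) apply to them. For $\eps=0$, equation \eqref{eq:weighted} is the affine normal flow. It has the round solution
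\[
 R(t)=(1-t/t_*)^{t_*},\qquad t<t_*=\frac{n+1}{2n}.
\]

\begin{lem}\label{lem:stab}
Let $h_j$ solve \eqref{eq:weighted} with $\eps_j\to0$, arbitrary $Q_j\in\mathcal Q_+$, and initial bodies $K_j\to K$. Let $\bar h$ be the affine normal flow of the convex body $K$. If $t_1$ is less than its extinction time, then $h_j\to\bar h$ uniformly on $\Sph\times[0,t_1]$.
\end{lem}

\begin{proof}
Place the origin at the extinction point of $\bar h$. By dilating $\bar h$ and shifting time slightly, we obtain affine normal flows $h_\pm$ which are smooth on $[0,t_1]$, arbitrarily close to $\bar h$, and satisfy $h_-(0)<h_K<h_+(0)$. Let $F_\pm$ be their speeds, and fix a small $\sigma>0$.

Suppose that $h_j$ first touches $h_-+\sigma(t_1-t)$ from above. At that point $D^2h_j\ge D^2h_-$ and $F_j\ge F_-+\sigma$. But \eqref{eq:weighted} and \eqref{eq:Qbound} give $F_j\le F_-+o(1)$, which is impossible for large $j$. In particular, $h_j$ exists on $[0,t_1]$.

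Let $v_j$ be as in \eqref{eq:Qbound} and put $\psi=(\langle v_j,x\rangle^2+\rho^2|x|^2)^{1/2}$. Suppose that $h_j$ first touches $h_+-\sigma(t_1-t)-\sigma\psi$ from below. At that point
\[
 0<D^2h_j\le D^2h_+-\sigma D^2\psi,\qquad F_j\le F_+-\sigma .
\]
Where $|\langle v_j,x\rangle|\le\rho$, the matrix $D^2\psi\ge0$ has an eigenvalue at least $c/\rho$. For a small fixed $\rho$ the touching point therefore lies outside this strip. There $Q_j^{\eps_j/2}\to1$ uniformly, so $F_j\ge F_+-o(1)$. This is again impossible.
\end{proof}

\subsection{Normalization}\

For a continuous function $v$, let $S(v)$ be the symmetric matrix such that $\langle S(v)x,x\rangle$ is the even part of $\pi v$.

\begin{lem}\label{lem:norm}
Let $h$ be a support function with $\|h-1\|$ small. There is a unique pair $(\Lambda,z)$ near $(I,0)$, with $\Lambda$ symmetric, such that
\[
 u(x)=h(\Lambda x)+\langle z,x\rangle-1\quad\text{satisfies}\quad\pi u=0 .
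\]
The maps $h\mapsto\Lambda,z,u$ are Lipschitz in the supremum norm. If $h_j,h_j'\to1$ and $(h_j-h_j')/d_j\to v$ uniformly, then
\[
 (u_j-u_j')/d_j\to(1-\pi)v\quad\text{uniformly},\qquad(\Lambda_j-\Lambda_j')/d_j\to-S(v).
\]
\end{lem}

\begin{proof}
After a change of variables in the integrals defining $\pi$, the function $\pi u$ is smooth in $(\Lambda,z,h)$ for $h\in C(\Sph)$. At $(I,0,1)$, its derivative in $(\Lambda,z)$ is the isomorphism $(S,z)\mapsto\langle Sx,x\rangle+\langle z,x\rangle$. The implicit function theorem gives the assertions about $\Lambda$ and $z$. For those about $u$, write
\[
 h\circ\Lambda-h'\circ\Lambda'=(h-h')\circ\Lambda+(h'\circ\Lambda-h'\circ\Lambda').
\]
By convexity, the subgradients of $h'$ at $y$ are uniformly close to $y/|y|$ when $h'$ is close to $1$. So the last bracket equals $\langle(\Lambda-\Lambda')x,x\rangle+o(|\Lambda-\Lambda'|)$.
\end{proof}

We call $u$ the \emph{normalization} of $h$. The construction commutes with orthogonal maps.

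\subsection{The linear model}\

Put $\mathcal L=(\Delta+2n)/(n+1)$. It vanishes on harmonics of degree two and is negative on those of higher degree. Fix $\tau_0\ge1$ so large that $\mathcal P=e^{\tau_0\mathcal L}$ satisfies
\begin{equation}\label{eq:P}
 \|\mathcal Pu\|\le\tfrac18\|u\|\qquad\text{whenever }\pi u=0,
\end{equation}
and set
\[
 \mathcal Rg=-\frac1{n+1}\int_0^{\tau_0}e^{\tau\mathcal L}g\,d\tau,\qquad
 \kappa=\frac{(n+2)\tau_0}{2(n+1)} .
\]
Both $\mathcal P$ and $\mathcal R$ map $L^n$ into $W^{2,n}$, so they are compact from $L^n$ to $C(\Sph)$. Define $T\in(0,t_*)$ by $R(T)=e^{-\tau_0}$. For $Q\in\mathcal Q$, let
\[
 G(Q)=\int\frac{Qx\otimes x}{Q(x)}\,d\mu .
\]
This matrix has trace one and is diagonal in an eigenbasis of $Q$.

\begin{lem}\label{lem:G}
\begin{enumerate}[(1)]
\item The degree-two component of $\frac12\log Q(x)$ is $\frac{n+2}2\langle(G(Q)-I/n)x,x\rangle$. In particular, $G$ is continuous on $\mathcal Q$.
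\item If two eigenvalues of $Q$ satisfy $\lambda_i>\lambda_j$, the corresponding eigenvalues of $G(Q)$ satisfy $G_i>G_j$.
\item Let $\Pi$ be the projection onto $E$. On matrices supported on $E$, the map $G$ is smooth near $\Pi/k$. It fixes $\Pi/k$, and its derivative there is $\frac k{k+2}$ times the identity.
\end{enumerate}
\end{lem}

\begin{proof}
Let $g=\frac12\log Q$ and $Y=\langle Sx,x\rangle$, with $S$ symmetric and trace-free. Then $\nabla g=Qx/Q(x)-x$, and so
\[
 2n\int gY\,d\mu=\int\langle\nabla g,\nabla Y\rangle\,d\mu=2\tr(SG(Q)).
\]
Since $\int Y^2d\mu=\frac2{n(n+2)}\tr S^2$, this proves (1). For (2), interchange $x_i$ and $x_j$ in the integral for $G_j$. The resulting integrand is smaller than that of $G_i$ almost everywhere. For (3), let $Q$ have eigenvalues $(1+z_i)/k$ on $E$, with $\sum z_i=0$. Averaging over $y\in\mathbb S^{k-1}$, we find that $G_i$ is the mean of $(1+z_i)y_i^2/(1+\sum_jz_jy_j^2)$. This equals $\frac1k+\frac{z_i}{k+2}+O(|z|^2)$.
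\end{proof}

\section{Linearization under degenerate weights}\label{sec:3}

A \emph{state} is a pair $(u,Q)$ such that $1+u$ is a support function, $\pi u=0$ and $Q\in\mathcal Q_+$. Let $h$ solve \eqref{eq:weighted} with $h(0)=1+u$. If $\|u\|$ and $\eps$ are small, Lemmas \ref{lem:stab} and \ref{lem:norm} allow us to normalize $e^{\tau_0}h(T)$. This gives a matrix $\Lambda$ and a function $u^+$. The \emph{successor} of $(u,Q)$ is $(u^+,Q^+)$, where
\[
 L=\frac{n\Lambda}{\tr\Lambda},\qquad Q^+=\frac{LQL}{\tr(LQL)} .
\]
By \eqref{eq:transform}, it describes the same solution at a later time, in a new affine frame.

A state is \emph{$\delta$-regular} if $h$ extends to a smooth solution on $[-1,0]$ with $\|h(t)-R(t)\|<\delta$ there. The time factor $\omega$ of a step is close to $e^{-\tau_0/t_*}$, which is less than $T$. Since $R$ is self-similar, Lemma \ref{lem:stab} gives the following.
\begin{equation}\label{eq:regular}
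 \text{For each $\delta>0$, the successor is $\delta$-regular if $\|u\|$ and $\eps$ are small enough.}
\end{equation}

\begin{prop}\label{prop:key}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $\eps\le\delta$, let $(u,Q)$ and $(u',Q')$ be $\delta$-regular, and put
\[
 g=\tfrac12\log\frac{Q(x)}{Q'(x)},\qquad d=\|u-u'\|+\eps\|g\|_n .
\]
Then $|\Lambda-\Lambda'|\le Cd$, and
\begin{align}
 \|u^+-u'^+-\mathcal P(u-u')-\eps(1-\pi)\mathcal Rg\|&\le\eta d,\label{eq:key1}\\
 |L-L'-\kappa\eps(G(Q)-G(Q'))|&\le\eta d.\label{eq:key2}
\end{align}
\end{prop}

The point is that $\delta$ does not depend on the smallest eigenvalues of $Q$ and $Q'$.

\subsection{Barriers}

\begin{lem}\label{lem:barrier}
Let $f\ge0$ be bounded and upper semicontinuous, with $\|f\|_m>0$. There is a smooth support function $\psi$ with $(\det D^2\psi)^{1/m}\ge f$ and $0<\psi\le C\|f\|_m$.
\end{lem}

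\begin{proof}
Choose a smooth even $\varrho\ge f^m$ with $c\|\varrho\|_1\le\varrho$ and $\|\varrho\|_1\le C\|f\|_m^m$. By (A4), solve $\det D^2\psi=\varrho$. Let $V$ be the volume of the resulting body. The isoperimetric inequality gives
\[
 c\,\|\varrho\|_1\max\psi\le\int\psi\varrho\,d\mu\le CV\le C\|\varrho\|_1^{n/m}. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:touch}
Let $h,h'$ solve \eqref{eq:weighted} with weights $Q,Q'$, with $\eps\le1$ and with speeds $F,F'\in[c,C]$. Suppose that at some point
\[
 D^2h+\Psi\le(1+a)D^2h',\qquad \Psi\ge0,\quad|a|\le\tfrac12 .
\]
Then, at that point, $F'-F\le C_1(|a|+\eps|g|)-c_1(\det\Psi)^{1/m}$.
\end{lem}

\begin{proof}
Put $A=(1+a)D^2h'$. By \eqref{eq:weighted} and \eqref{eq:Qbound}, $\det A\le C$. Concavity of $\log\det$ and the arithmetic-geometric mean inequality give
\[
 \log\det D^2h\le\log\det A-\tr(A^{-1}\Psi)\le\log\det D^2h'+m|a|-c(\det\Psi)^{1/m}.
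\]
By \eqref{eq:weighted}, we have $(1-p)\log(F'/F)=\log\det D^2h-\log\det D^2h'-\eps g$. Finally, $F'-F$ equals $\log(F'/F)$ times a number in $[c,C]$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\

The case $d=0$ is trivial. Otherwise it suffices to prove the estimates, with $o(d_j)$ on the right, along a subsequence of any sequence of pairs with $\eps_j\le\delta_j\to0$. Note that $d_j\to0$. Fix $T_1\in(T,t_*)$. By regularity and Lemma \ref{lem:stab}, both $h_j$ and $h_j'$ tend to $R$ uniformly on $[-1,T_1]$. Put
\[
 w_j=\frac{h_j-h_j'}{d_j},\qquad \hat g_j=\frac{\eps_jg_j}{d_j},\qquad\text{so that}\quad\|w_j(0)\|+\|\hat g_j\|_n=1 .
\]
We may assume that $w_j(0)\rightharpoonup w_0$ and $\hat g_j\rightharpoonup\hat g$ weakly in $L^n$, and that $Q_j$ and $Q_j'$ converge in $\mathcal Q$. Let $\Sigma\subset\Sph$ be the union of the kernels of the two limits. It is closed and has measure zero.

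\smallskip\noindent\emph{Step 1: the speeds.}
By (A3), $(t+1)F_j$ is non-decreasing. Hence, for $t\in[-\frac14,T]$,
\[
 c\,\big(h_j(-\tfrac12)-h_j(-\tfrac14)\big)\le F_j(t)\le C\big(h_j(T)-h_j(T_1)\big).
\]
So $c\le F_j\le C$ and $\partial_tF_j\ge-C$ on this interval. It follows that
\begin{equation}\label{eq:BV}
 \int_0^T|\partial_tF_j(x,t)|\,dt\le C\qquad\text{for every }x.
\end{equation}
The same holds for $F_j'$.

\smallskip\noindent\emph{Step 2: $w_j$ is bounded.}
By Lemma \ref{lem:barrier}, choose $\psi_j\le C$ with $c_1(\det D^2\psi_j)^{1/m}\ge1+C_1|\hat g_j|$. Put $a(t)=\Gamma e^{\Gamma t}$ with $\Gamma$ large. Then $w_j<ah_j'-\psi_j$ at $t=0$. At a first point of equality,
\[
 D^2h_j+d_jD^2\psi_j\le(1+d_ja)D^2h_j',\qquad F_j'-F_j\ge d_j(\dot ah_j'-aF_j').
\]
Lemma \ref{lem:touch} gives $F_j'-F_j\le C_1d_ja$. This is a contradiction if $\Gamma=\Gamma(n)$ is large. Exchanging the two solutions, we obtain $|w_j|\le C$ on $[0,T]$.

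\smallskip\noindent\emph{Step 3: convergence away from $\Sigma$.}
On a compact set disjoint from $\Sigma$, the weights $Q_j^{\eps_j/2}$ tend smoothly to $1$. Extend them from this set to functions tending smoothly to $1$ on $\Sph$. The flows with the extended weights, started from $R(-1)$, tend smoothly to $R$. We apply (A5) with these flows as $\varphi$. By Step 1 we may cap the speed at a large constant, so that the operator is defined and degenerate elliptic on all symmetric matrices. Together with Schauder estimates, this shows that $h_j,h_j'\to R$ smoothly on compact subsets of $(\Sph\setminus\Sigma)\times[0,T]$.

Subtracting the two equations gives
\begin{equation}\label{eq:diff}
 \tr(W_jD^2w_j)=f_j+\chi_j\,\partial_tw_j,
\end{equation}
where
\begin{align*}
 W_j&=\int_0^1\operatorname{cof}D^2\big(sh_j+(1-s)h_j'\big)\,ds,\qquad
 f_j=\frac{Q_j^{\eps_j/2}-Q_j'^{\,\eps_j/2}}{d_j}F_j^{p_j-1},\\
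 \chi_j&=(1-p_j)\,Q_j'^{\,\eps_j/2}\int_0^1\big(sF_j+(1-s)F_j'\big)^{p_j-2}ds .
\end{align*}
By \eqref{eq:Qbound}, $|f_j|\le C|\hat g_j|$. Away from $\Sigma$, the coefficients converge smoothly to those of a uniformly parabolic equation. We use the interior $W^{2,1}_n$ estimate, noting that $n>(m+2)/2$. A subsequence of $w_j$ then converges locally uniformly on $(\Sph\setminus\Sigma)\times(0,T]$ to a bounded function $w$.

\smallskip\noindent\emph{Step 4: the limit equation holds across $\Sigma$.}
The tensor $W_j$ is divergence-free. For smooth $\phi$ vanishing at $t=T$, equation \eqref{eq:diff} therefore gives
\begin{equation}\label{eq:weak}
 \iint w_j\tr(W_jD^2\phi)=\iint f_j\phi-\iint w_j\,\partial_t(\chi_j\phi)-\int(\chi_jw_j\phi)\big|_{t=0}.
\end{equation}
Let $Z$ be a small neighbourhood of $\Sigma$. Outside $Z$ we can pass to the limit by Step 3. By \eqref{eq:BV} and H\"older's inequality, the contribution of $Z$ to the right side is at most $C_\phi\,\mu(Z)^{1-1/n}$.

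For the left side, note that $\int\tr W_j\,d\mu$ is a fixed multiple of the average over $s$ of the intrinsic volume $V_{n-2}$ of the body with support function $sh_j+(1-s)h_j'$. It therefore converges to its value for the ball of radius $R(t)$. The integrand is non-negative and converges uniformly outside $Z$. Hence
\[
 \limsup_j\int_0^T\!\!\int_Z\tr W_j\le C\mu(Z).
\]
Letting $\mu(Z)\to0$ and using $(-\dot R)^{-n-1}=R^m$, we find that $w$ is a weak solution, on the whole sphere, of
\[
 R^{-1}(\Delta+m)w=\hat g+(n+1)\frac{\partial_tw}{-\dot R},\qquad w(0)=w_0 .
\]
In the variables $v=w/R$ and $\tau=-\log R$, this reads $\partial_\tau v=\mathcal Lv-\hat g/(n+1)$. Thus $w$ is continuous on $\Sph\times(0,T]$, and
\begin{equation}\label{eq:limit}
 e^{\tau_0}w(T)=\mathcal Pw_0+\mathcal R\hat g .
\end{equation}

\smallskip\noindent\emph{Step 5: uniform convergence at time $T$.}
Let $x_j\to x_0\in\Sigma$ and $\sigma>0$. Set
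\[
 \Phi_j=(w(x_0,T)+2\sigma)\langle x_0,x\rangle+\Gamma\big[(1+T-t)h_j'-R(t)\langle x_0,x\rangle\big].
\]
The bracket tends uniformly to $R(t)(1-\langle x_0,x\rangle+T-t)$, which is positive except at $(x_0,T)$. We can therefore fix $\Gamma$ so that $\Phi=\lim\Phi_j$ satisfies
\[
 \Phi\ge w+\sigma\ \text{ on }\Sph\times[T/2,T],\qquad \Phi(\cdot,T/2)\ge\sup_j\sup|w_j|+\sigma .
\]
By Step 1 there is $\Gamma_1$, independent of $j$, with $\Gamma_1>C_1\Gamma(1+T)+|\partial_t\Phi_j|$.

Let $Z$ be a closed neighbourhood of $\Sigma$. By Lemma \ref{lem:barrier}, there is $\psi_j$ with
\[
 c_1(\det D^2\psi_j)^{1/m}\ge\Gamma_1+C_1|\hat g_j|\ \text{ on }Z,\qquad
 0<\psi_j\le C\big(\Gamma_1\mu(Z)^{\frac1m}+\mu(Z)^{\frac1m-\frac1n}\big).
\]
Choose $Z$ so thin that $\psi_j\le\sigma/2$. For large $j$, the inequality $w_j<\Phi_j-\psi_j$ holds at $t=T/2$, and it holds outside $Z$ for $t\in[T/2,T]$. Suppose there is a first point of equality in $Z$. Since $D^2$ annihilates linear functions, Lemma \ref{lem:touch} applies there with $a=d_j\Gamma(1+T-t)$ and $\Psi=d_jD^2\psi_j$. It gives
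\[
 \partial_t\Phi_j\le\partial_tw_j=\frac{F_j'-F_j}{d_j}\le C_1\Gamma(1+T)-\Gamma_1,
\]
contrary to the choice of $\Gamma_1$. Hence $\limsup w_j(x_j,T)\le w(x_0,T)+2\sigma$. Let $\sigma\to0$ and exchange the two solutions. Together with Step 3, this proves that $w_j(T)\to w(T)$ uniformly.

\smallskip\noindent\emph{Step 6: conclusion.}
By compactness of $\mathcal P$ and $\mathcal R$, the functions $\mathcal Pw_j(0)+\mathcal R\hat g_j$ also converge uniformly to \eqref{eq:limit}. Lemma \ref{lem:norm} now gives \eqref{eq:key1}, since $\pi w_j(0)=0$. It also gives
\[
 \Lambda_j-\Lambda_j'=-\eps_jS(\mathcal Rg_j)+o(d_j).
\]
Up to $o(d_j)$, the difference $L_j-L_j'$ is the trace-free part of this matrix. On harmonics of degree two, $\mathcal R$ is multiplication by $-\tau_0/(n+1)$. So \eqref{eq:key2} follows from Lemma \ref{lem:G}(1). \qed

\section{The type of a solution}\label{sec:4}

We use three small constants depending only on $n$. First $\theta$ is chosen, then $\eta\le\frac18$ is chosen small in terms of $\theta$, and then $\delta\le\eta$ is given by Proposition \ref{prop:key}. Finally $\eps_*$ is chosen small in terms of all three.

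The state $(0,I/n)$ is $\delta$-regular and is its own successor, with $L=I$. Comparing with it in Proposition \ref{prop:key}, we find that every $\delta$-regular state satisfies
\begin{equation}\label{eq:contract}
 \|u^+\|\le\tfrac14\|u\|+\tfrac12C_0\eps,\qquad C_0=C_0(n).
\end{equation}
Call a state \emph{admissible} if it is $\delta$-regular and $\|u\|<C_0\eps$. By \eqref{eq:regular} and \eqref{eq:contract}, the successor of an admissible state is admissible. For admissible states, \eqref{eq:key2} gives
\begin{equation}\label{eq:drift}
 L=I+\kappa\eps\big(G(Q)-I/n\big)+O(\eta\eps).
\end{equation}

\begin{lem}\label{lem:entry}
There is $\delta_0>0$ such that, for small $\eps$, the following hold.
\begin{enumerate}[(1)]
\item The orbit of a state with $\|u\|\le\delta_0$ is defined for all steps. It is admissible after a number of steps depending only on $n$ and $\eps$.
\item Every solution of \eqref{eq:flow} is, at some time and in some affine frame, a state with $\|u\|\le\delta_0$.
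\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:regular}, choose $\delta_1\le\delta$ so that $\|u\|,\eps\le\delta_1$ implies that the successor is $\delta$-regular. Then choose $\delta_0$ so that $\|u\|,\eps\le\delta_0$ implies that it is $\delta_1$-regular. If $C_0\eps\le\delta_1$, induction with \eqref{eq:contract} proves (1).

Suppose that (2) fails for bodies $K_j$ and exponents $\eps_j\to0$. After affine maps, which only change the weight, John's theorem lets us assume that $K_j$ converges to a convex body $K$. By (A2), at some time the affine normal flow of $K$ has an affine image as close to the unit ball as we wish. Lemmas \ref{lem:stab} and \ref{lem:norm} give a contradiction.
\end{proof}

Let $(u_j,Q_j)$ be an orbit of admissible states of a solution $K_t$, taken at times $t_j$. If $A_j$ is the linear part of the $j$-th frame, then
\begin{equation}\label{eq:frame}
 Q_j=\frac{A_jA_j^t}{\tr(A_jA_j^t)},\qquad A_{j+1}=e^{\tau_0}\Lambda_jA_j .
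\end{equation}
The numbers $r_i(t_j)$ are comparable to the reciprocals of the singular values of $A_j$. The volume drops by a definite factor at each step, so $t_j\to t_K$. Since the bodies are nested, $r_i(t)$ is comparable to $r_i(t_j)$ for $t\in[t_j,t_{j+1}]$.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $Q$, and put $s_i=\log(\lambda_1/\lambda_i)$.

\begin{lem}\label{lem:type}
There is $c_\theta>0$ such that, for an admissible state, $s_i\ge\theta$ implies $s_i^+\ge s_i+c_\theta\eps$.
\end{lem}

\begin{proof}
By \eqref{eq:drift}, $L$ is a scalar multiple of $e^{\kappa\eps G(Q)}(I+O(\eta\eps))$. The matrix $e^{\kappa\eps G}Qe^{\kappa\eps G}$ has eigenvalues $\lambda_ie^{2\kappa\eps G_i}$. By Lemma \ref{lem:G}(2), these are again in decreasing order. By the min-max principle, congruence by $I+O(\eta\eps)$ multiplies each ordered eigenvalue by $1+O(\eta\eps)$. Thus
\[
 s_i^+=s_i+2\kappa\eps(G_1-G_i)+O(\eta\eps).
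\]
On the compact set $\{Q\in\mathcal Q:\lambda_i\le e^{-\theta}\lambda_1\}$, the continuous function $G_1-G_i$ is positive. The claim follows if $\eta$ is small.
\end{proof}

Consequently, for each orbit of admissible states there is $k$ such that
\begin{equation}\label{eq:type}
 s_k<\theta\ \text{ at all steps},\qquad s_{k+1}\to\infty\ \text{ at least linearly, if }k<n.
\end{equation}
This $k$ is the number of indices $i$ for which $r_i(t)/r_1(t)$ stays bounded. It therefore depends only on $K$, and we call it the \emph{type} of $K$.

\section{Convergence to the limit shapes}\label{sec:5}

\subsection{Comparison of two orbits}\

Fix $k$. A \emph{$k$-state} is an admissible state with $s_k<\theta$ and $s_{k+1}>\log(1/\theta)$, whose $k$ largest eigenvalues belong to $E$. We write
\[
 Q=(1-\tr N)M\oplus N\quad\text{on }E\oplus E^\perp,\qquad\tr M=1 .
\]
If $k=n$, the block $N$ and all conditions involving it are omitted. Note that $|Q-\Pi/k|\le C\theta$.

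For a symmetric matrix $Q$ near $\Pi/k$, let $\Pi_Q$ be the spectral projection for its $k$ largest eigenvalues. Let $O(Q)$ be the orthogonal polar factor of $\Pi_Q\Pi+(I-\Pi_Q)(I-\Pi)$. It maps $E$ onto the range of $\Pi_Q$, depends smoothly on $Q$, and equals $I$ for block-diagonal $Q$. From now on we follow each step by the rotation $O=O(Q^+)$. That is, we replace $(u^+,Q^+)$ by $(u^+\circ O,O^tQ^+O)$, keeping the notation, and we replace $A_{j+1}$ by $O^tA_{j+1}$. The modified step commutes with $O(k)\times O(n-k)$. After a rotation, every orbit of type $k$ eventually consists of $k$-states.

For two $k$-states, put
\[
 \xi=\|u-u'\|,\qquad b=|M-M'|,\qquad
 e=\Big\|g-\tfrac12\log\frac{M(x_E)}{M'(x_E)}\Big\|_n+|N-N'| .
\]
Let $\beta=\frac1{4n}$. Since $\log(1+y)\le Cy^\beta$ and $|x_E|^{-1/2}$ is integrable,
\begin{equation}\label{eq:e}
 e\le C(|N|+|N'|)^\beta .
\end{equation}

\begin{lem}\label{lem:pair}
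For two $k$-states, we have $|\Lambda-\Lambda'|\le C(\xi+\eps b+\eps e)$, and
\begin{align}
 \xi^+&\le\tfrac12\xi+C_2\eps(b+e),\label{eq:pair1}\\
 b^+&\ge(1+2c_2\eps)b-C_2\eta\xi-C_2\eps e .\label{eq:pair2}
\end{align}
The constants $C_2,c_2$ are independent of $\theta$ and $\eta$.
\end{lem}

\begin{proof}
We have $d\le\xi+C\eps(b+e)$ and $|Q-Q'|\le C(b+e)$. This gives the bound for $\Lambda-\Lambda'$. By \eqref{eq:key2} and parts (1) and (3) of Lemma \ref{lem:G},
\begin{equation}\label{eq:LL}
 L-L'=\frac{k\kappa\eps}{k+2}\,(M-M')\oplus0+O\big((\theta+\eta)\eps b+\eps e+\eta\xi\big).
\end{equation}
The rotation $O$ and the new block $M^+$ are smooth functions $O(Q,L)$ and $\mathcal M(Q,L)$ near $(\Pi/k,I)$.

Since $O(Q,I)=I$ for block-diagonal $Q$, we have
\[
 |O-O'|\le C|L-L'|+C\eps|Q-Q'| .
\]
Every support function satisfies $|\nabla h|^2\le\max h^2-h^2$. So the Lipschitz constant of $u'^+$ is at most $C\sqrt\eps$. Now \eqref{eq:key1} and \eqref{eq:P} give \eqref{eq:pair1}.

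Put $L_*=I+\kappa\eps(\Pi/k-I/n)$. It is scalar on each block, so $\mathcal M(Q,L_*)=M$ for all block-diagonal $Q$. By \eqref{eq:drift} and continuity of $G$, we have $|L'-L_*|\le o(1)\eps$, where $o(1)\to0$ as $\theta,\eta\to0$. Hence
\[
 \mathcal M(Q,L')-\mathcal M(Q',L')=M-M'+o(1)\,\eps\,(b+e).
\]
At $(\Pi/k,I)$, the derivative of $\mathcal M$ with respect to $L$ sends $S$ to $\frac2k$ times the trace-free part of its $E$-block. Combining this with \eqref{eq:LL}, we obtain
\[
 M^+-M'^+=\Big(1+\frac{2\kappa\eps}{k+2}\Big)(M-M')+o(1)\,\eps b+O(\eps e+\eta\xi).
\]
This proves \eqref{eq:pair2}.
\end{proof}

In the rest of the paper $\theta$ and $\eta$ are fixed, so $c_\theta$ depends only on $n$.

\begin{lem}\label{lem:asym}
Consider two orbits consisting of $k$-states for all $j\ge0$. Then
\[
 \xi_j+b_j+e_j+|\Lambda_j-\Lambda_j'|\le C\big(\xi_0+|N_0|^\beta+|N_0'|^\beta\big)\exp(-c\eps j).
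\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:type} and \eqref{eq:e},
\[
 e_j\le\bar e_j:=C(|N_0|+|N_0'|)^\beta\exp(-c\eps j).
\]
Put $y=b-4C_2\eta\xi$. For small $\eta$, Lemma \ref{lem:pair} gives
\[
 y_{j+1}\ge(1+c_2\eps)y_j-C\eps\bar e_j .
\]
The sequence $y_j$ is bounded and $\bar e_j$ is non-increasing. So $y_j\le C\bar e_j$ for every $j$, since otherwise $y_j$ would tend to infinity. Thus $b_j\le4C_2\eta\xi_j+C\bar e_j$, and \eqref{eq:pair1} becomes $\xi_{j+1}\le\frac34\xi_j+C\eps\bar e_j$. The claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}\

\noindent\emph{Each type occurs.}
Start from a state $(0,Q)$, where $Q$ is scalar on $E$ and on $E^\perp$ and $s_{k+1}$ is large. Its orbit is invariant under $O(k)\times O(n-k)$. Each step changes $s_{k+1}$ by a bounded amount, and the number of steps needed to become admissible does not depend on $Q$. So we may assume that $s_{k+1}>\theta$ at that stage. From then on $s_{k+1}$ increases, and $s_k=0$ by symmetry. Hence the orbit has type $k$.

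\smallskip\noindent\emph{The limit.}
Apply Lemma \ref{lem:asym} to an orbit of $k$-states and its shift by one step. This shows that $u_j$, $M_j$ and $\Lambda_j$ converge exponentially, to limits $u_*$, $M_*$ and $\Lambda_*$. Applying the lemma to two different orbits shows that these limits do not depend on the orbit. The image of an orbit under $O(k)\times O(n-k)$ is another orbit, so the limits are invariant under this group. Therefore
\[
 M_*=\tfrac1kI,\qquad \Lambda_*=\ell_1\Pi+\ell_2(I-\Pi).
\]
Let $P_k$ be the body with support function $1+u_*$. For $k=n$, the function $u_*$ is constant and $\pi u_*=0$, so $P_n$ is the unit ball.

\smallskip\noindent\emph{Convergence at all times.}
Let $h$ be the solution of an admissible state $(u_0,Q_0)$ of type $k$. Normalizing $h(t)/R(t)$ for $t\in[0,T]$ gives a continuous path of states from $(u_0,Q_0)$ to its successor. By Lemma \ref{lem:stab}, all of them have $\|u\|\le\delta_0$. Their orbits describe the same solution, so they have type $k$. By compactness of $[0,T]$ and Lemma \ref{lem:type}, after a fixed number of steps they all become $k$-states, up to rotation. Lemma \ref{lem:asym} then shows that they converge to $(u_*,\Pi/k)$ uniformly in the parameter $t$.

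The time of the $j$-th state of these orbits depends continuously on $t$, and it runs from $t_j$ to $t_{j+1}$. Hence every time close to $t_K$ is attained. This proves (1). If $k=n$, then $Q\to I/n$, so by \eqref{eq:frame} the frames are asymptotically similarities. Since the limit is a ball, we may replace them by homotheties.

\smallskip\noindent\emph{The axes.}
Let $k<n$. By \eqref{eq:drift},
\begin{equation}\label{eq:ell}
 \log\ell_1-\log\ell_2=\frac{\kappa\eps}k+O(\eta\eps)>0 .
\end{equation}
The matrix $\Lambda_*$ commutes with $A_jA_j^t$, and $\Lambda_j=\Lambda_*\big(I+O(\exp(-c\eps j))\big)$. By \eqref{eq:frame} and the min-max principle, the $k$ largest singular values of $A_j$ are comparable to $(e^{\tau_0}\ell_1)^j$. The others are comparable to $(e^{\tau_0}\ell_2)^j$. This proves (2), with
\[
 1+\gamma_k=\frac{\tau_0+\log\ell_1}{\tau_0+\log\ell_2}.
\]

\smallskip\noindent\emph{The expansion \eqref{eq:expansion}.}
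By \eqref{eq:regular}, successors of admissible states are $o(1)$-regular as $\eps\to0$. So Proposition \ref{prop:key} applies to them with $\eta=o(1)$. Then \eqref{eq:ell} and $\ell_2\to1$ give the formula for $\gamma_k$.

Next, compare an orbit with $(0,I/n)$ in \eqref{eq:key1} and let $j\to\infty$. The rotations tend to $I$, and $g$ tends in $L^n$ to $\log|x_E|$ plus a constant. We obtain
\[
 (I-\mathcal P)u_*=\eps(1-\pi)\mathcal R\log|x_E|+o(\eps).
\]
On the kernel of $\pi$ we have $\mathcal R=(I-\mathcal P)(\Delta+2n)^{-1}$. By \eqref{eq:P}, this gives $u_*=\eps\phi_k+o(\eps)$, where $\phi_k=(\Delta+2n)^{-1}(1-\pi)\log|x_E|$.

\smallskip\noindent\emph{The limits are distinct.}
Suppose that $P_l=AP_k+z$ for a sequence $\eps\to0$. Both bodies tend to the unit ball, so $A^tA\to I$ and $z\to0$. The polar decomposition and the uniqueness in Lemma \ref{lem:norm} show that $A$ is orthogonal and $z=0$. Hence $\phi_l$ is the composition of $\phi_k$ with an orthogonal map. But the singular support of $\phi_k$ is a great sphere of dimension $n-k-1$, which is empty for $k=n$. So $l=k$. \qed

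\section{The generic shape}\label{sec:6}

\begin{proof}[Proof of Theorem \ref{thm-generic}]
We have already seen that each type occurs.

Let $K$ have type at most $l<n$. At some late step, its state is admissible and has $s_{l+1}>\theta$. For a body near $K$, use the same time and the same frame, and then normalize. By (A1) and Lemma \ref{lem:norm}, the resulting state is also admissible and has $s_{l+1}>\theta$. By Lemma \ref{lem:type}, its type is at most $l$. This proves openness.

For density, it suffices to show that a smooth uniformly convex body $K$ of type $k\ge2$ is a limit of such bodies of smaller type. Suppose not. Then all smooth uniformly convex bodies near $K$ have type $k$. Below, $C_K$ denotes constants depending on $K$, $n$ and $\eps$.

\smallskip\noindent\emph{Step 1: a relative estimate.}
Let $(u_j,Q_j)$ be the orbit of $K$. By Theorem \ref{thm-main}(2), the condition number of $N_j$ is at most $C_K$. For a second $k$-state, put $\nu=|N-N'|/|N|$, with $\nu=0$ if $k=n$. Assume that $\nu$ is small enough to ensure $N/2\le N'\le2N$.

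Let $X=N(x-x_E)/M(x_E)$, so that $Q(x)/M(x_E)=1-\tr N+X$. Then $|X-X'|\le C_K(\nu+b)X$ and $X'\ge cX$. Since $\|\min(1,X)\|_n\le C|N|^\beta$, we obtain
\begin{equation}\label{eq:rel1}
 e\le C_K(\nu+b)|N|^\beta .
\end{equation}

The new block $N^+$ is a smooth function of $(M,N,L)$. It vanishes when $N=0$, because congruence preserves rank. So its derivatives in $M$ and $L$ are $O(|N|)$. At the limit of the orbit, $L$ is scalar on each block, so the derivative in $N$ is a positive multiple of the identity. Hence
\begin{equation}\label{eq:rel2}
 \nu^+\le(1+\tfrac12c_2\eps)\nu+C_K(\xi+b+e)
\end{equation}
whenever both states, and their matrices $L$, are sufficiently close to the limit.

\smallskip\noindent\emph{Step 2: an invariant cone.}
Consider the conditions
\begin{equation}\label{eq:cone}
 b>0,\qquad\xi\le4C_2\eps b,\qquad\nu\le\Gamma b .
\end{equation}
We choose $\Gamma$ large in terms of $C_K$ and $\eps$, and then choose a large step $j_0$. Let a second orbit of type $k$ be sufficiently close to the first at step $j_0$. By Lemma \ref{lem:asym}, for all $j\ge j_0$ both orbits are as close to the limit as we wish. In particular, $\Gamma b_j$ is small.

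If \eqref{eq:cone} holds at a step $j\ge j_0$, then Step 1 applies. By \eqref{eq:rel1}, the ratio $e/b$ is as small as we wish. For small $\eta$, inequalities \eqref{eq:pair1}, \eqref{eq:pair2} and \eqref{eq:rel2} then give
\[
 b^+\ge(1+c_2\eps)b,\qquad\xi^+\le4C_2\eps b,\qquad\nu^+\le\Gamma(1+c_2\eps)b .
\]
So \eqref{eq:cone} persists and $b_j\to\infty$, which is absurd. It remains to find bodies arbitrarily near $K$ for which \eqref{eq:cone} holds at step $j_0$.

\smallskip\noindent\emph{Step 3: entering the cone.}
Let $h=1+u_{j_0}$. Since $k\ge2$, there is a trace-free symmetric matrix $S$ supported on $E$ with $|S|=1$. Put
\[
 \phi(x)=\frac{d}{d\zeta}\Big|_{\zeta=0}h\big((I+\zeta S)x\big).
\]
The linearization of \eqref{eq:flow} along $K_t$, for $0\le t\le t_{j_0}$, is uniformly parabolic with smooth coefficients. Its solution operator maps $C^\infty(\Sph)$ onto a dense subspace of $C(\Sph)$. Indeed, a measure annihilating the range generates a solution of the adjoint equation which vanishes at $t=0$. By backward uniqueness \cite{LM60}, the measure is zero.

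Hence, for any $\sigma>0$, there is a smooth family $K^\zeta$ with $K^0=K$ whose support functions at time $t_{j_0}$, in the frame of step $j_0$, satisfy
\[
 \|h^\zeta-h-\zeta\phi\|\le\sigma\zeta\qquad\text{for small }\zeta>0 .
\]
Apply the linear map $(I+\zeta S)^{-1}$. The support function is then $h+O(\sigma\zeta)$. The weight remains block-diagonal, $M$ changes by an amount between $c\zeta$ and $C\zeta$, and $N$ is multiplied by $1+O(\zeta)$. Finally, normalize and rotate. By Lemma \ref{lem:norm}, this changes the frame by $O(\sigma\zeta)$. For small $\sigma$ and $\zeta$, we obtain a $k$-state with
\[
 \xi\le C\sigma\zeta,\qquad b\ge c\zeta,\qquad\nu\le C\zeta .
\]
If $\sigma$ is small compared with $\eps$, then \eqref{eq:cone} holds. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $K$ has type $n$, it shrinks to a round point. Otherwise $r_n/r_1\to\infty$, so the isoperimetric ratio tends to infinity. This is the generic case by Theorem \ref{thm-generic}. A solution of \eqref{eq:iso} shrinks homothetically under \eqref{eq:flow}, so it has type $n$ and is a ball. Equation \eqref{eq:iso} then forces $h$ to be constant, and hence $h=1$.
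\end{proof}

\end{document}
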